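# Subspace theorems for values of E-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Schmidt's Subspace Theorem for linear forms whose coefficients are values at rational points of arbitrary E-functions with rational Taylor coefficients. For all values of E-functions at algebraic points, we prove the $p$-adic Subspace Theorem outside a sparse set of heights. We obtain optimal linear independence measures in the rational case, and show that every transcendental E-value is an S-number. We also show that no irrational real E-value, in particular not $e$, has an automatic expansion in any base. Finally, E-values and values of Mahler functions generate linearly disjoint extensions of $\overline{\mathbb Q}$.

## 1. Introduction

An *E-function* is a series $\sum a_nz^n/n!\in\overline{\mathbb Q}[[z]]$ that satisfies a linear differential equation over $\overline{\mathbb Q}(z)$, and for which the conjugates of $a_n$ and the common denominator of $a_0,\dots,a_n$ grow at most exponentially. Let $\mathbf E$ be the ring of values of E-functions at algebraic points. Fischler and Rivoal [FR1] study this ring, and the associated differential operators, with a view to their Diophantine properties. The guiding expectation in the subject is that transcendental elements of $\mathbf E$ behave like almost all numbers.

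Let $\mathcal R$ be the ring of E-functions with rational coefficients. Let $\mathbb F\subset\mathbb R$ be the fraction field of $\{f(1):f\in\mathcal R\}$, and let $\overline{\mathbb F}$ be its algebraic closure in $\mathbb C$.

If $\alpha$ and the coefficients of an E-function $f$ lie in a number field $K$, then expanding $f(\alpha z)$ in a $\mathbb Q$-basis of $K$ gives $f(\alpha)\in K\mathbb F$. Thus $\mathbf E\subset\overline{\mathbb F}$. For example, $e$, $\tan 1$ and $J_0(1)$ lie in $\mathbb F$, while $e^{\sqrt2}$ and $\sqrt{1+e}$ lie in $\overline{\mathbb F}$.

Let $w_n(\xi)$ be the supremum of the $w$ for which $0<|P(\xi)|<H(P)^{-w}$ has infinitely many solutions $P\in\mathbb Z[X]$ of degree at most $n$. A transcendental $\xi$ is an *S-number* if $w_n(\xi)=O(n)$. The irrationality exponent of a real irrational $\xi$ is $w_1(\xi)+1$.

### Previous results

* **Rational coefficients.** Fischler and Rivoal [FR3], extending Zudilin [Zu], proved that an irrational $f(1)$ with $f\in\mathcal R$ has irrationality exponent 2. Optimal exponents for linear forms were known under additional hypotheses: for example, for exponentials of rationals [Ba], and for all the components of a differential system at a regular point [Sh]. Chudnovsky [Ch] announced a general optimal linear independence measure in 1984, but his zero estimate has a gap (see [FR3]).
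* **Number fields of degree $d$.** The best general bound for the irrationality exponent was $d(m+1)^d$, where $m$ is the order of an inhomogeneous equation for $f$ [FR2, FR3]. For $w_n(e^\alpha)$ the best general bound was about $(2d^2+2d\sqrt{d^2-d}-d)n-1$ [FR4].
* **Mahler's classification.** Adamczewski and Faverjon [AF1, AF2] proved $w_n(\xi)=O(n^\tau)$ for $\xi\in\mathbf E$, with $\tau$ depending on $\xi$. They conjectured that every transcendental element of $\mathbf E$ is an S-number [AF1, §2.3].
* **Digits.** Let $p(n,\xi,b)$ count the distinct blocks of length $n$ in the base-$b$ expansion of $\xi$. For algebraic irrationals, $p(n,\xi,b)/n\to\infty$ [AB]. For $e$, the best bound on the limit superior was $\limsup p(n,e,b)/n\ge 4/3$ [BKK].

### New results

**Theorem A.** *Let $L_1,\dots,L_n$ be linearly independent linear forms in $n$ variables with coefficients in $\mathbb F$, and let $\varepsilon>0$. The nonzero solutions $x\in\mathbb Z^n$ of*
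$$|L_1(x)\cdots L_n(x)|\le\|x\|^{-\varepsilon}$$
*lie in finitely many proper subspaces of $\mathbb Q^n$.*

**Theorem B.** (i) *Let $\xi_1,\dots,\xi_n\in\mathbb F$ be linearly independent over $\mathbb Q$, and let $\varepsilon>0$. There is $c>0$ such that, for all nonzero $a\in\mathbb Z^n$,*
$$|a_1\xi_1+\dots+a_n\xi_n|\ge \frac{c\,H^{1-\varepsilon}}{H_1\cdots H_n},\qquad H_i=\max(1,|a_i|),\quad H=\max_i H_i .$$

(ii) *If $\xi\in\overline{\mathbb F}$ is transcendental and $d=[\mathbb F(\xi):\mathbb F]$, then $w_n(\xi)\le 2dn-1$ for all $n$. In particular, every transcendental element of $\mathbf E$ is an S-number.*

Part (i) is optimal by Minkowski's theorem, and it gives $w_n(\xi)=n$ for transcendental $\xi\in\mathbb F$. In part (ii), $d\le[K:\mathbb Q]$ for $\xi=f(\alpha)$ as above. A real irrational $f(\alpha)$ therefore has irrationality exponent at most $2[K:\mathbb Q]$.

Call a set $\mathcal Q\subset[2,\infty)$ **sparse** if there is an integer $M$ with the following property: for every $\Omega>1$ and all $X\ge X_0(\Omega)$, the set $\mathcal Q\cap[X,X^\Omega]$ is covered by $M$ intervals of the form $[Y,Y^2]$.

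Bounded sets are sparse, and so are finite unions of sparse sets. Raising all elements to a fixed power $\ge1$ does not affect sparseness. A sequence $Q_k\to\infty$ with $\log Q_{k+1}/\log Q_k$ bounded is not sparse.

Let $K\subset\mathbb C$ be a number field and $S\ni\infty$ a finite set of places of $\mathbb Q$. Let $\mathbb Z_S$ be the ring of $S$-integers and $\mathcal O_S$ its integral closure in $K$. Let $\Sigma$ be the set of all embeddings $\sigma:K\to\overline{\mathbb Q}_v$ with $v\in S$, where $\overline{\mathbb Q}_\infty=\mathbb C$. Each target carries its standard absolute value. Put $\|x\|_S=\max_{\sigma,j}|\sigma x_j|$.

**Theorem C.** *For each $\sigma\in\Sigma$, let $L_{\sigma1},\dots,L_{\sigma n}$ be independent linear forms in $n$ variables over $\overline{\mathbb Q}_v$. Suppose their coefficients lie in $\overline{\mathbb F}$ if $v=\infty$, and are algebraic numbers otherwise. For each $\varepsilon>0$ there are finitely many proper subspaces of $K^n$ which, for all $Q$ outside a sparse set, contain every solution of*
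$$x\in\mathcal O_S^n,\qquad \|x\|_S\le Q,\qquad \prod_{\sigma\in\Sigma}\prod_{i=1}^n|L_{\sigma i}(\sigma x)|\le Q^{-\varepsilon}.$$

**Theorem D.** *For every real irrational $\xi\in\overline{\mathbb F}$ and every integer $b\ge2$,*
$$\limsup_{n\to\infty}p(n,\xi,b)/n=\infty .$$

Automatic sequences have complexity $O(n)$ [Co]. Hence no finite automaton generates the decimal expansion of $e$, $e^{\sqrt2}$ or $J_0(1)$.

A *Mahler function* is a series $f\in\overline{\mathbb Q}[[z]]$ satisfying $\sum_{i=0}^s p_i(z)f(z^{q^i})=0$, where $q\ge2$ is an integer, $p_i\in\overline{\mathbb Q}[z]$ and $p_0\neq0$. It converges near $0$ and is meromorphic in the unit disc. Let $\mathbf M$ be the $\overline{\mathbb Q}$-algebra generated by the values of all Mahler functions, for all $q$, at all algebraic points of the open unit disc other than poles.

**Theorem E.** *$\overline{\mathbb F}$ and $\mathbf M$ are linearly disjoint over $\overline{\mathbb Q}$. In particular, $\mathbf E\cap\mathbf M=\overline{\mathbb Q}$.*

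For example, $e$, $e^{\sqrt2}$ and $\sum_{n\ge0} 2^{-2^n}$ are algebraically independent. We know of no earlier general result of this kind.

We do not prove that the sparse set in Theorem C can be taken bounded. For real irrational $\xi\in\overline{\mathbb F}$, the theorem shows that the denominators of the solutions of $|\xi-p/q|<q^{-2-\varepsilon}$ form a sparse set. This resembles Schneider's precursor [Sn] of Roth's theorem. The conjecture that $e^{\sqrt2}$ has irrationality exponent exactly 2 remains open.

### Method and quoted results

Everything rests on Proposition 1. Its proof uses Siegel's construction, Shidlovskii's degree argument, and a form of Chudnovsky's graded Padé approximation. The dimension count is the one familiar from the functional theory [Os].

The new point is to work inside a differential submodule of minimal slope, in the spirit of [FW], rather than prove that no obstruction exists as in [FR3]. The zero estimate then needs no hypothesis. For Theorem C, Proposition 1 replaces Siegel's lemma in Schmidt's method [Sc].

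Besides Siegel's lemma, Minkowski's theorems and standard height inequalities, we use three published results.

**André's theorem** [An, §4]. Every E-function satisfies a monic linear differential equation with coefficients in $\overline{\mathbb Q}[z,1/z]$.

For $f\in\mathcal R$, applying a $\mathbb Q$-linear projection $\overline{\mathbb Q}\to\mathbb Q$ gives such an equation over $\mathbb Q[z,1/z]$.

**The generalized Roth lemma** (qualitative form of [BG, Lemma 7.5.19]). Given $m\ge1$, $n\ge2$ and $\eta>0$, there is $\kappa\in(0,1)$ with the following property. Let $P\ne0$ be a rational polynomial in $m$ blocks of $n$ variables, homogeneous of degree $d_h\ge1$ in block $h$, with $d_{h+1}\le\kappa d_h$. Let $H_1,\dots,H_m\subset\mathbb Q^n$ be hyperplanes whose heights are all sufficiently large in terms of $P$ and $\eta$. Then some partial derivative of $P$, of order $k_h$ in block $h$ with $\sum k_h/d_h\le\eta$, does not vanish identically on $H_1\times\dots\times H_m$.

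**The unit equation theorem** [Ev1]. For fixed $c_i\in K^\times$, the equation $\sum c_iy_i=0$ has, up to scaling, only finitely many solutions in $\mathcal O_S^\times$ with no vanishing proper subsum.

## 2. Minkowski's theorem with a fixed span

**Proposition 1.** *Let $L_1,\dots,L_n$ be linear forms in $n$ variables with coefficients in $\mathbb F$, and let $e_1,\dots,e_n$ be real numbers with positive sum. There is a nonzero subspace $U\subset\mathbb Q^n$ such that, for every sufficiently large $Q$, the space $U$ is spanned by vectors $x\in U\cap\mathbb Z^n$ satisfying*
$$|L_i(x)|\le Q^{e_i}\qquad(1\le i\le n).$$

The content of the proposition is that $U$ does not depend on $Q$.

*Proof.* After decreasing the $e_i$ slightly, we may multiply the forms by nonzero constants. So assume $L_i=\sum_jf_{ij}(1)x_j$ with $f_{ij}\in\mathcal R$. Write $e_i=\gamma-c_i$ with all $c_i>0$. The mean $\bar c$ of the $c_i$ is less than $\gamma$.

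Put $k=\mathbb Q(z)$ and $\mathcal A=\mathbb Q[z,1/z]$. Let $\mathcal K\supset k$ be the fraction field of $\mathcal R$.

**Step 1. Linear forms on a differential module.** By André's theorem, the $f_{ij}$ occur among the entries of a vector $f\in\mathcal R^s$ with $f'=Bf$ and $B\in M_s(\mathcal A)$. Let $\Psi$ be the matrix, holomorphic near $1$, defined by
$$\Psi'=-\Psi B,\qquad \Psi(1)=I .$$
Its Taylor coefficients at $1$ are rational, and $\Psi(z)f(z)=f(1)$.

Inside the field of meromorphic germs at $1$, let $S_D$ be the $k$-span of the products of at most $D$ entries of $\Psi$. It is stable under differentiation, and $1\le\dim S_D\le(D+1)^{s^2}$. Since this growth is polynomial, we can fix $D$ with
$$\bar c\,\dim S_{D+1}<\gamma\dim S_D. \tag{1}$$
Fix a $k$-basis $(u_l)$ of $S_{D+1}$, and write $u_l'=\sum_{l'}b_{ll'}u_{l'}$ with $b_{ll'}\in k$.

In the differential ring $k[\Psi]\otimes_k\mathcal K$, the elements $\phi_a=\sum_b\Psi_{ab}\otimes f_b$ have derivative zero. Multiplication of germs maps $\phi_a$ to the constant $f_a(1)$. Let $\phi_{ij}$ be the element corresponding to $f_{ij}$. Define $k$-linear maps $\Lambda_{il}:S_D^n\to\mathcal K$ by
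$$\sum_j(P_j\otimes1)\phi_{ij}=\sum_lu_l\otimes\Lambda_{il}(P).$$
Multiplying germs, and differentiating, give respectively
$$L_i(P(z))=\sum_lu_l(z)\,\Lambda_{il}(P)(z), \tag{2}$$
$$\Lambda_{il}(P')=\Lambda_{il}(P)'+\sum_{l'}b_{l'l}\,\Lambda_{il'}(P). \tag{3}$$

**Step 2. The choice of $U$.** Give $\Lambda_{il}$ the weight $c_i$. For a nonzero $k$-subspace $M\subset S_D^n$, let $w(M)$ be the largest total weight of a subfamily of the $\Lambda_{il}$ whose restrictions to $M$ are linearly independent over $\mathcal K$. Call $w(M)/\dim M$ the *slope* of $M$. Only finitely many slopes occur.

Among the nonzero subspaces stable under differentiation, choose $M$ of minimal slope $\mu$ and, subject to this, of minimal dimension $\rho$. The slope of $S_D^n$ is at most $\bar c\dim S_{D+1}/\dim S_D$, so $\mu<\gamma$ by (1). Fix $\delta>0$ such that

* every nonzero proper stable subspace of $M$ has slope greater than $\mu+2\delta$;
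* $\mu+(\rho+1)\delta<\gamma$.

Let $S_D^0$ be the $\mathcal A$-span of the products defining $S_D$. Since $\mathcal A$ is a principal ideal domain, $M\cap(S_D^0)^n$ is free of rank $\rho$. It is stable under differentiation. Fix a basis $m_1,\dots,m_\rho$ of it. In this basis, differentiation acts on coordinates as
$$\nabla=\frac d{dz}+\Gamma,\qquad\Gamma\in M_\rho(\mathcal A).$$

The $m_a$ are holomorphic at $1$, and $m_a(1)\in\mathbb Q^n$. Let $U$ be the span of the $m_a(1)$. The $m_a$ satisfy a linear differential system that is regular at $1$, so they cannot all vanish there. Hence $U\neq0$.

From now on $T$ is a large real parameter, and implied constants do not depend on it.

**Step 3. The auxiliary vector.** Fix a subfamily $I$ of the $\Lambda_{il}$ realizing $w(M)$. On $M$, each $\Lambda_{il}$ is a $\mathcal K$-linear combination of members of $I$ of weight at least $c_i$. Otherwise, adding it to $I$ or exchanging it for a lighter member would increase the total weight.

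Fix $g\in\mathcal R\setminus\{0\}$ such that all $g\Lambda_{il}(m_a)$ lie in $\mathcal R$. Put $N=\lfloor(\mu+\delta)T\rfloor$, and seek
$$P=\sum_ap_am_a,\qquad p_a=N!\sum_{\nu=0}^Np_{a\nu}\frac{z^\nu}{\nu!},\qquad p_{a\nu}\in\mathbb Z .$$
For each $\Lambda\in I$, of weight $c$, we require $\operatorname{ord}_0\,g\Lambda(P)\ge cT$. If $g\Lambda(m_a)=\sum_t\alpha_{at}z^t/t!$, then
$$g\Lambda(P)=N!\sum_{t\ge0}\Big(\sum_{a,\nu}\binom t\nu p_{a\nu}\,\alpha_{a,t-\nu}\Big)\frac{z^t}{t!}. \tag{4}$$

We thus have at most $\rho\mu T+\rho$ linear equations in at least $\rho(\mu+\delta)T$ unknowns. After clearing denominators, their coefficients are integers of size $\exp O(T)$. Siegel's lemma gives $P\ne0$ with $|p_{a\nu}|\le\exp O(T)$. By (4) and Stirling's formula,
$$|g\Lambda(P)(z)|\le T^{(\mu+\delta-c)T}\exp O(T)\qquad(|z|\le2).$$

Fix a small circle $\mathcal C$ centred at $1$ which avoids the zeros of $g$, the poles of the $u_l$, and the poles of the coefficients of the linear combinations above. Using these combinations and (2), we obtain, for all $i$ and $l$,
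$$\operatorname{ord}_0\Lambda_{il}(P)\ge c_iT-O(1), \tag{5}$$
$$\max_{z\in\mathcal C}|L_i(P(z))|\le T^{(\mu+\delta-c_i)T}\exp O(T). \tag{6}$$

**Step 4. The zero estimate.** Identify $M$ with $k^\rho$ by means of the $m_a$. Let $Y$ be the matrix solution of $\nabla Y=0$ near $1$ with $Y(1)=I$. We first recall Shidlovskii's observation:

*The entries of the reduced echelon basis of a stable subspace $M'\subset M$ are rational functions of degree bounded independently of $M'$.*

To see this, extend scalars to meromorphic germs. Then $Y^{-1}M'$ is stable under coordinatewise differentiation, so its reduced echelon basis is constant. The Plücker coordinates of $M'$ are therefore proportional to elements of the finite-dimensional $\mathbb C$-space $\mathcal V$ spanned by the minors of $Y$. So each entry in question is a rational function equal to a quotient of two elements of $\mathcal V$. In a fixed $\mathbb C(z)$-basis of $\mathbb C(z)\mathcal V$, the elements of $\mathcal V$ have coordinates of bounded degree. Our quotient is a quotient of two such coordinates, which proves the observation.

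Now let $M'$ be the $k$-span of all derivatives of $P$, and let $r=\dim M'$. Then $P,\dots,P^{(r-1)}$ is a basis of $M'$. Let $\Delta\neq0$ be its determinant with respect to the reduced echelon basis $v_1,\dots,v_r$. Write $p=(p_a)$. Then $\Delta$ is a minor of $(p,\nabla p,\dots,\nabla^{r-1}p)$. It is thus a Laurent polynomial whose largest exponent is at most $rN+O(1)$.

Take a subfamily realizing $w(M')$. Complete it, using coordinate forms of the basis $(v_b)$, to a $\mathcal K$-basis $\Lambda_1,\dots,\Lambda_r$ of $\operatorname{Hom}_k(M',\mathcal K)$. Then
$$\det\big(\Lambda_a(P^{(j)})\big)_{1\le a\le r,\ 0\le j<r}=\Delta\cdot\det\big(\Lambda_a(v_b)\big).$$
By (3) and (5), the left side has order at least $w(M')T-O(1)$ at $0$.

The last determinant is nonzero. By Shidlovskii's observation, after multiplication by a nonzero polynomial it lies in a fixed finite-dimensional $\mathbb Q$-subspace of $\mathcal K$. Nonzero elements of such a space have only finitely many orders at $0$. So the order of this determinant is bounded above, and $\operatorname{ord}_0\Delta\ge w(M')T-O(1)$. Consequently
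$$0\le\operatorname{ord}_1\Delta\le\big(r(\mu+\delta)-w(M')\big)T+O(1).$$
For large $T$, the choice of $\delta$ forces $M'=M$. Then $\tau:=\operatorname{ord}_1\Delta$ satisfies $\tau\le\rho\delta T+O(1)$.

The vector $y=Y^{-1}p$ satisfies $y^{(j)}=Y^{-1}\nabla^jp$, and its Wronskian is $\Delta/\det Y$. The $\tau$-th derivative of this Wronskian is nonzero at $1$. That derivative is a sum of determinants formed from the $y^{(j)}$ with $j<\tau+\rho$. Hence the vectors $(\nabla^jp)(1)$ with $j<\tau+\rho$ span $\mathbb Q^\rho$, and the corresponding vectors $P^{(j)}(1)$ span $U$.

**Step 5. Conclusion.** Let $b$ be a common denominator of the coefficients of $\Gamma$ and of the $m_a(1)$. Since $p\in\mathbb Z[z]^\rho$, the vector $x_j=b^{j+1}P^{(j)}(1)$ lies in $\mathbb Z^n$. For $j<\tau+\rho$, Cauchy's inequality and (6) give
$$|L_i(x_j)|\le j!\,T^{(\mu+\delta-c_i)T}\exp O(T)\le T^{(\mu+(\rho+1)\delta-c_i)T}\exp O(T).$$
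For large $T$ this is at most $T^{(\gamma-c_i)T}$. Choose $T$ with $T^T=Q$. ∎

## 3. Proofs of Theorems A and B

**Lemma 2.** *Given $N\ge1$ and $A,\varepsilon>0$, there is a finite set of tuples $(e_1,\dots,e_N)$, each with negative sum, with the following property. If $Q>1$, $0\le t_i\le Q^A$ and $\prod t_i\le Q^{-\varepsilon}$, then one of these tuples satisfies $t_i\le Q^{e_i}$ for all $i$.*

*Proof.* The numbers $\max(\log t_i/\log Q,\,-NA-\varepsilon)$ are bounded and have sum at most $-\varepsilon$. Round them up to multiples of $\varepsilon/2N$. ∎

**Proof of Theorem A.** Apply Lemma 2 with $Q=\|x\|$. It suffices to fix $(e_i)$ with negative sum and to treat the integer solutions of $|L_i(x)|\le Q^{e_i}$ for large $Q$.

Define dual forms, again with coefficients in $\mathbb F$, by $x\cdot y=\sum L_i(x)L_i^*(y)$. Choose $\eta>0$ with $\sum(-e_i-\eta)>0$. Proposition 1 gives a fixed $U\ne0$ spanned by integer vectors $y$ with $|L_i^*(y)|\le Q^{-e_i-\eta}$. For these, $|x\cdot y|\le nQ^{-\eta}<1$. Hence $x\in U^\perp$. ∎

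**Proof of Theorem B(i).** We use induction on $n$, the case $n=1$ being clear. By symmetry assume $|a_1|=H$. Theorem A, applied to the forms $\sum\xi_ix_i,\ x_2,\dots,x_n$, gives the inequality outside finitely many rational hyperplanes.

On a hyperplane $a_j=\sum_{i\ne j}b_ia_i$, the form becomes $\sum_{i\neq j}a_i(\xi_i+b_i\xi_j)$. Its $n-1$ coefficients are linearly independent over $\mathbb Q$, and $\max_{i\ne j}|a_i|\asymp H$. The induction hypothesis applies. ∎

**Proof of Theorem B(ii).** Let $F$ be the minimal polynomial of $\xi$ over $\mathbb F$. Fix an integer $t\ge3$, and put $D=ndt$ and $\gamma=(t+2)/2n$. Every $R\in\mathbb Q[X]$ of degree less than $D$ has a unique expansion
$$R=\sum_{j=0}^{nt-1}R_jF^j,\qquad R_j\in\mathbb F[X],\quad\deg R_j<d .$$
The coefficients of the $R_j$ are $D$ linear forms in $R$, with coefficients in $\mathbb F$. Give those of $R_j$ the exponent $\gamma-\max(0,t-j)$. These exponents have sum $dt/2>0$. Let $U\neq0$ be the space of polynomials given by Proposition 1.

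Let $P\in\mathbb Z[X]$ be irreducible, of degree between $1$ and $n$, with height $H$, leading coefficient $a$ and roots $\beta_i$. Excluding finitely many $P$, we may assume that $P$ does not divide every element of $U$. Put
$$\delta_i=\min(1,|\xi-\beta_i|),\qquad Q=\prod_i\delta_i^{-1}.$$
Since $|\xi-\beta_i|\asymp\delta_i\max(1,|\beta_i|)$, we have $|P(\xi)|\asymp H/Q$.

If $Q$ is large, Proposition 1 supplies $R\in\mathbb Z[X]$, not divisible by $P$, which satisfies the bounds with parameter $Q$. We have $Q^{-1}\le\delta_i$, and $|F(\beta_i)|\ll\delta_i$ whenever $\delta_i<1$. Hence
$$|R(\beta_i)|\ll Q^\gamma\delta_i^t\max(1,|\beta_i|)^D .$$
The resultant of $P$ and $R$ is a nonzero integer, so
$$1\le|a|^D\prod_i|R(\beta_i)|\ll H^DQ^{n\gamma-t}=H^{ndt}Q^{1-t/2}.$$
Thus $Q\ll H^{2ndt/(t-2)}$, a bound which also holds when $Q$ is bounded.

Taking $t$ large gives $|P(\xi)|\gg H^{1-2nd-\varepsilon}$. The same bound follows for reducible $P$, because the product of the heights of its irreducible factors is $\ll H(P)$. ∎

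## 4. Proof of Theorem C

We first work over $\mathbb Q$. For $v\in S$, call a linear form *admissible* if its coefficients lie in $\overline{\mathbb F}\cap\mathbb R$ (for $v=\infty$), or are algebraic elements of $\mathbb Q_v$ (for finite $v$).

Fix independent admissible forms $L_{v1},\dots,L_{vn}$ for each $v\in S$. Fix real numbers $e_{vi}$ with $\sum_{v,i}e_{vi}=-\gamma<0$. Put
$$\Pi(Q)=\{x\in\mathbb Z_S^n:\ |L_{vi}(x)|_v\le Q^{e_{vi}}\text{ for all }v,i\}.$$
We shall repeatedly use the inequality
$$\prod_{v\in S}|y|_v\ge1\qquad(y\in\mathbb Z_S\setminus\{0\}). \tag{7}$$
Applied to determinants, it shows that $\Pi(Q)$ does not span $\mathbb Q^n$ when $Q$ is large.

**Lemma 3.** *Suppose $\mathcal Q$ is not sparse, and let $m\ge1$ and $\omega>1$. Then for some $\Omega$ there are chains $Q_1,\dots,Q_m$ in $\mathcal Q$, with $Q_1$ arbitrarily large, such that $Q_{h+1}\ge Q_h^\omega$ and $Q_m\le Q_1^\Omega$.*

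*Proof.* Otherwise, for each $\Omega$ and all large $X$, the set $\mathcal Q\cap[X,X^\Omega]$ contains no $m$ elements with $Q_{h+1}\ge Q_h^\omega$. Covering it greedily from below takes at most $m$ intervals $[Y,Y^{2\omega}]$. So $\mathcal Q$ is sparse. ∎

### 4.1. When $\Pi(Q)$ spans a hyperplane

**Proposition 4.** *Let $n\ge2$, and let $\mathcal Q$ be the set of $Q$ for which $\Pi(Q)$ spans a hyperplane $H(Q)$. Either $H(Q)$ is constant for large $Q\in\mathcal Q$, or $\mathcal Q$ is sparse.*

*Proof.* Suppose first that one hyperplane $H$, with equation $a\cdot x=0$ and $a\in\mathbb Z^n$, occurs for arbitrarily large $Q$. Write $a\cdot x=\sum_ia_{vi}L_{vi}(x)$. Among the indices with $a_{vi}\ne0$, choose $i(v)$ maximizing $e_{vi}$.

The forms $L_{vi}$ with $i\ne i(v)$ are independent on $H$. Apply (7) to the determinant of $n-1$ independent points of $\Pi(Q)$, computed in a $\mathbb Z_S$-basis of $H\cap\mathbb Z_S^n$. This gives $\sum_v\sum_{i\ne i(v)}e_{vi}\ge0$, so $\sum_ve_{v,i(v)}\le-\gamma$. Hence $\prod_v|a\cdot x|_v\ll Q^{-\gamma}$ on $\Pi(Q)$. By (7), $\Pi(Q)\subset H$ for all large $Q$, which gives the first alternative.

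We may therefore assume that the height of $H(Q)$ tends to infinity. Suppose that $\mathcal Q$ is not sparse.

**Parameters.** Put $C=\max_{v,i}(1,|e_{vi}|)$ and $e_v=\sum_ie_{vi}$. Let $g$ bound the degree of the field generated by the coefficients at each $v$, over $\mathbb F$ if $v=\infty$ and over $\mathbb Q$ otherwise. Choose $\eta\in(0,1)$, and then $m$, so that
$$(3|S|+2)C\eta<\frac\gamma n,\qquad g|S|\,\frac{C^2}{m\eta^2}<\frac\eta2 . \tag{8}$$
Take $\kappa$ from the generalized Roth lemma. Take chains as in Lemma 3, with $\omega=2/\kappa$. For each chain put
$$d_1=\lceil\Omega/\eta\rceil,\qquad\Theta=d_1\log Q_1,\qquad d_h=\lceil\Theta/\log Q_h\rceil .$$
Then
$$\Theta\le d_h\log Q_h\le(1+\eta)\Theta,\qquad d_{h+1}\le\kappa d_h . \tag{9}$$
Only finitely many tuples $(d_h)$ are possible. We restrict to chains giving **one fixed tuple**, with $Q_1\to\infty$. Implied constants may depend on this tuple.

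**Auxiliary polynomials.** Let $V$ be the space of rational polynomials of multidegree $(d_1,\dots,d_m)$ in blocks $x_1,\dots,x_m$ of $n$ variables. For each $v$, expand its elements in the monomials $\prod_{h,i}L_{vi}(x_h)^{j_{hi}}$. Put
$$s_v(j)=\sum_h\frac1{d_h}\sum_ie_{vi}j_{hi},$$
and call $j$ *bad at $v$* if $s_v(j)>m(e_v/n+\eta)$.

For a uniformly chosen monomial, $s_v(j)$ is a sum of $m$ independent random variables, each of mean $e_v/n$ and bounded by $C$. By Chebyshev's inequality, the proportion of monomials that are bad at $v$ is at most $C^2/(m\eta^2)$.

Let $V_0\subset V$ consist of the polynomials whose bad coefficients vanish at every finite $v\in S$. Each such coefficient imposes at most $g$ rational equations. By (8), $\dim V_0\ge\frac12\dim V$.

Each bad coefficient at $\infty$ is a fixed linear combination of at most $g$ linear forms with coefficients in $\mathbb F$. By (8), all these forms together have rank $r<\eta\dim V_0$ on $V_0$. Choose $r$ independent ones and give them the exponent $\eta-1$. Complete them by rational forms to a basis of the linear forms on $V_0$, and give the added forms the exponent $\eta$. The exponents have sum $\eta\dim V_0-r>0$.

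Proposition 1 now gives a fixed nonzero subspace $U\subset V_0$. For every large $X$, it is spanned by integer polynomials $P$ whose coefficients are $\ll X^\eta$ and whose bad coefficients at $\infty$ are $\ll X^{\eta-1}$. Take $X=\exp(2Cm\Theta)$.

**Vanishing.** Let $\partial$ be a partial derivative of order $k_h$ in block $h$, with $\sum k_h/d_h\le\eta$. Choose a basis of $H(Q_h)$ inside $\Pi(Q_h)$. Let $x_h$ be a linear combination of this basis with coefficients in $\{0,\dots,d_1\}$. Then $|L_{vi}(x_h)|_v\ll Q_h^{e_{vi}}$.

Applying $\partial$ to the monomial with exponent $j$ gives a fixed combination of monomials with exponents $j'\le j$, where $s_v(j')\le s_v(j)+C\eta$. By (9), the $v$-adic absolute value of the result at $x=(x_h)$ is
$$\ll\exp\big(\Theta(s_v(j)+2Cm\eta)\big).$$
Put $B_v=\exp\big(m\Theta(e_v/n+3C\eta)\big)$. The last expression is at most $B_v$ if $j$ is not bad at $v$, and at most $XB_v$ in all cases.

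For our polynomials $P$ we therefore have $|\partial P(x)|_v\ll B_v$ at finite $v$, and $|\partial P(x)|_\infty\ll X^\eta B_\infty$. Thus
$$\prod_{v\in S}|\partial P(x)|_v\ll\exp\Big(m\Theta\big(-\gamma/n+(3|S|+2)C\eta\big)\Big).$$
By (8), this tends to $0$ as $Q_1\to\infty$. So $\partial P(x)=0$ for large $Q_1$, by (7). Since $\partial P$ has degree at most $d_1$ in each block, it vanishes identically on $\prod_hH(Q_h)$.

By linearity, the same holds for every element of $U$. Fix one nonzero element of $U$, independently of the chain. As the heights of all the $H(Q_h)$ tend to infinity, this contradicts the generalized Roth lemma. ∎

### 4.2. Reduction to hyperplanes

This is Schmidt's reduction. It uses Evertse's form [Ev2] of a lemma of Davenport, which we prove for arbitrary real coefficients.

**Lemma 5.** *Let $\ell_1,\dots,\ell_n$ be independent forms on $\mathbb R^n$, and let $g_1,\dots,g_n$ be a basis. Suppose $|\ell_i(g_j)|\le\lambda_j$, where $\lambda_1\le\dots\le\lambda_n$. After permuting the $\ell_i$, there are vectors $h_j\in g_j+\sum_{l<j}\mathbb Zg_l$ with $|\ell_i(h_j)|\ll_n\min(\lambda_i,\lambda_j)$.*

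*Proof.* We use induction on $n$, the case $n=1$ being clear. Let $W$ be the span of $g_1,\dots,g_{n-1}$. Renumber the forms so that $\ell_n=\sum_{i<n}\alpha_i\ell_i$ on $W$, with $|\alpha_i|\le1$. The induction hypothesis gives $h_1,\dots,h_{n-1}$, and this relation gives $|\ell_n(h_j)|\ll\lambda_j$ for $j<n$.

Choose reals $t_j$ with $\ell_i(g_n-\sum_{j<n} t_jh_j)=0$ for $i<n$. Put $h_n=g_n-\sum_{j<n}\lfloor t_j\rfloor h_j$. Then $|\ell_i(h_n)|\ll\lambda_i$ for $i<n$. Finally, $\ell_n-\sum_{i<n}\alpha_i\ell_i$ takes the same value at $h_n$ and at $g_n$, so $|\ell_n(h_n)|\ll\lambda_n$. ∎

**Proposition 6.** *There are finitely many proper subspaces of $\mathbb Q^n$ such that, for each $Q$ outside a sparse set, one of them contains $\Pi(Q)$.*

*Proof.* We may assume that $Q$ is large and $\Pi(Q)\ne\{0\}$, so $n\ge2$. The conditions at the finite places define a lattice in $\mathbb R^n$ of covolume $\asymp Q^{-\sum_{v\neq\infty}\sum_i e_{vi}}$. Put $\ell_i=Q^{-e_{\infty i}}L_{\infty i}$. Let $\lambda_1\le\dots\le\lambda_n$ be the successive minima of the lattice for the norm $\max|\ell_i|$, attained at $g_1,\dots,g_n$.

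We have $\lambda_1\le1$ and $\lambda_n\le Q^{O(1)}$. Minkowski's second theorem gives $\prod\lambda_j\asymp Q^\gamma$, so $\lambda_n\gg Q^{\gamma/n}$. Consider the successive ratios of minima, starting from the last minimum that is at most $1$. We find $k<n$ with
$$\lambda_{k+1}>1,\qquad\lambda_k/\lambda_{k+1}\le Q^{-\gamma/n^2}.$$
The span $W$ of $g_1,\dots,g_k$ contains $\Pi(Q)$.

Take $h_j$ as in Lemma 5. There are only finitely many possibilities for $k$ and for the permutation. For subsets $I,J\subset\{1,\dots,n\}$ of size $n-k$, put
$$L_{vI}=\bigwedge_{i\in I}L_{vi},\qquad h_J=\bigwedge_{j\in J}h_j,\qquad e_{vI}=\sum_{i\in I}e_{vi},\qquad\lambda_I=\prod_{i\in I}\lambda_i .$$
For each $v$, the $L_{vI}$ are independent admissible forms on $\bigwedge^{n-k}\mathbb Q^n$. Let $I_0=\{k+1,\dots,n\}$. For $J\ne I_0$, expanding determinants gives
$$|L_{vI}(h_J)|_v\le Q^{e_{vI}}\quad(v\ne\infty),\qquad|L_{\infty I}(h_J)|\ll Q^{e_{\infty I}}\lambda_I .$$
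For $I=I_0$, the second bound improves by the factor $\lambda_k/\lambda_{k+1}$, because $J$ contains an index at most $k$. The product of these bounds over all $v$ and $I$ is
$$\ll\big(Q^{-\gamma}\lambda_1\cdots\lambda_n\big)^{\binom{n-1}{k}}\,\lambda_k/\lambda_{k+1}\ll Q^{-\gamma/n^2}.$$

By Lemma 2, the $h_J$ with $J\neq I_0$ all lie in a set $\Pi'(Q)$ defined by the $L_{vI}$ and by one of finitely many exponent tuples with negative sum. As $\Pi'(Q)$ does not span the whole space, it spans the same hyperplane as these $h_J$.

By Proposition 4, this hyperplane belongs to a fixed finite set when $Q$ is outside a sparse set. It is the kernel of $y\mapsto y\wedge h_1\wedge\dots\wedge h_k$, so it determines $W$. ∎

### 4.3. Number fields

Fix an integral basis $(\omega_a)$ of $K$. It identifies $\mathcal O_S^n$ with $\mathbb Z_S^{n[K:\mathbb Q]}$. For each $v$, the maps $x\mapsto L_{\sigma i}(\sigma x)$ with $\sigma$ above $v$ become $n[K:\mathbb Q]$ independent linear forms.

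Their coefficients lie in a finite extension of $\mathbb Q_v$. Expand them in a $\mathbb Q_v$-basis of this extension consisting of algebraic numbers, using $1,\sqrt{-1}$ for $v=\infty$. The component forms are admissible; for $v=\infty$ this holds because $\overline{\mathbb F}$ is stable under complex conjugation. At rational points, each component is bounded by a constant times the original form. By multilinearity of the determinant, we can select one component of each form so that the selected forms are independent.

Let $x$ solve the system in Theorem C, with $Q$ large. At each vector $\omega_ax$, the selected forms are $\ll|L_{\sigma i}(\sigma x)|$. By Lemma 2, all the $\omega_ax$ lie in a single set $\Pi(Q)$, with exponents taken from a finite list of tuples with negative sum.

By Proposition 6, for $Q$ outside a sparse set, $Kx$ lies in one of finitely many proper $\mathbb Q$-subspaces $W\subset K^n$. So $x$ lies in the proper $K$-subspace $\{y:Ky\subset W\}$. This proves Theorem C. ∎

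## 5. Proof of Theorem D

We use the approximations of [AB]. We may assume $\xi=\sum_{i\ge1}a_ib^{-i}\in(0,1)$. Suppose that $p(n,\xi,b)\le Cn$ for all $n$, with $C$ an integer.

Fix $n$. Two of the first $2Cn+1$ blocks of length $2n$ coincide. So there are $0\le r<r+t\le2Cn$ with $a_{r+i}=a_{r+t+i}$ for $1\le i\le2n$. Put $s=r+t\lceil n/t\rceil$. Then
$$s-r\ge n,\qquad s\le(2C+1)n,\qquad a_{r+i}=a_{s+i}\quad(1\le i\le n).$$
The point $x(n)=(b^s,\,b^r,\,\lfloor b^s\xi\rfloor-\lfloor b^r\xi\rfloor)$ thus satisfies $|\xi x_1-\xi x_2-x_3|\le b^{-n}$.

Take $K=\mathbb Q$, and let $S$ consist of $\infty$ and the primes dividing $b$. Use the forms $x_1,\ x_2,\ \xi x_1-\xi x_2-x_3$ at $\infty$, and the coordinate forms at the primes. With $Q_n=b^{(2C+1)n}$ we have $\|x(n)\|_S\le Q_n$. The product of all the forms at $x(n)$ is at most $b^{-n}=Q_n^{-1/(2C+1)}$.

The set $\{Q_n\}$ is not sparse. By Theorem C, infinitely many $x(n)$ satisfy one nontrivial rational relation $c_1x_1+c_2x_2+c_3x_3=0$. Since $x(n)/b^s\to(1,0,\xi)$ and $\xi$ is irrational, $c_1=c_3=0$. Then $c_2b^r=0$, a contradiction. ∎

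## 6. Proof of Theorem E

The idea of applying a subspace theorem to truncated power series at $S$-units is due to Corvaja and Zannier [CZ].

Suppose $\sum_i\xi_i\mu_i=0$, where $\mu_i\in\mathbf M$ and the $\xi_i\in\overline{\mathbb F}$ are linearly independent over $\overline{\mathbb Q}$. We must show that every $\mu_i$ is zero.

A *representation* is a system of identities
$$b\,\mu_i=\sum_{j=1}^ta_j\,g_{ij}(u)\qquad\text{for all }i, \tag{10}$$
valid for all $Q$ in some non-sparse set. Here the $g_{ij}\in\overline{\mathbb Q}[[z_1,\dots,z_r]]$ are fixed series, convergent near $0$, with $r\ge1$. The quantities $b\in\mathbb C^\times$, $a\in\mathcal O_S^t$ and $u\in(\mathcal O_S^\times)^r$ depend on $Q$, while $K$ and $S$ are fixed. We require, for some constant $A\ge1$,
$$\|a\|_S\le Q^A,\qquad\|u\|_S\le Q^A,\qquad|u_h|\le Q^{-1/A}\quad(1\le h\le r).$$
The product formula then gives $|u_h|\ge Q^{-A|\Sigma|}$.

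**Step 1. A representation exists.** Consider one Mahler value $f(\alpha)$ with $\alpha\ne0$. The function $f$ is an entry of a vector $g$ satisfying $g(z)=B(z)g(z^q)$, with $B$ a matrix over $\overline{\mathbb Q}(z)$. Choose $\beta=\alpha^{q^{k_0}}$ in a disc about $0$ on which $g$ converges and $B$ has no nonzero pole.

Iterate the equation $k_0$ times and expand at $\alpha$. This expresses $f(\alpha)$ as a $\overline{\mathbb Q}$-linear combination of the values at $\beta$ of the entries of $g$ and finitely many of their derivatives. Adjoining these derivatives to $g$ gives a system of the same type, with no new poles.

Now iterate this system from $\beta$ to $u=\beta^{q^k}$, where $q^k\le\log Q<q^{k+1}$, and clear denominators. For suitable fixed $K$ and $S$ we obtain $bf(\alpha)=\sum a_jg_j(u)$. Here $u$ is an $S$-unit, and $b\ne0$ and the $a_j$ are elements of $\mathcal O_S$ of size $\exp O(q^k)=Q^{O(1)}$.

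The $\mu_i$ are polynomials in finitely many Mahler values. Use one variable for each value, expand, and multiply by a power of the product of the $b$'s. This gives (10).

Choose a representation with $r$ minimal and, subject to this, with $t$ minimal.

**Step 2. A nonzero polynomial over $K$ vanishes at $u$ only for a sparse set of $Q$.** Suppose otherwise. Apply the unit equation theorem to a minimal vanishing subsum. After passing to a non-sparse subset, $u^l$ is constant for some fixed nonzero $l\in\mathbb Z^r$. Passing to a further non-sparse subset, we may assume $l$ is primitive.

The vectors $(-\log|u_h|/\log Q)_h$ stay in a compact subset of $(0,\infty)^r$. So there is a point $\omega\in(0,\infty)^r$ each of whose neighbourhoods is visited for a non-sparse set of $Q$. We have $l\cdot\omega=0$, and hence $r\ge2$. Choose a basis $\gamma_1,\dots,\gamma_{r-1}$ of the real hyperplane $l^\perp$, with positive integer entries, in which $\omega$ has positive coordinates. This is possible because rational points are dense in $l^\perp$.

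Let $c$ be one of the points $u$. The monomial map given by the $\gamma_s$ is an isogeny from $\mathbb G_m^{r-1}$ onto the torus $z^l=1$. So we can write
$$u_h=c_h\prod_{s=1}^{r-1}w_s^{\gamma_{sh}} .$$
A fixed power of each $w_s$ is a fixed Laurent monomial in the $u_h/c_h$. Since $\mathcal O_S^\times$ is finitely generated, the $w_s$ are $S$-units of size $Q^{O(1)}$ in a fixed number field.

Restrict to large $Q$ and to a small neighbourhood of $\omega$. Then $|w_s|\le Q^{-1/A'}$ for some constant $A'$. Substitution in (10) gives a representation with $r-1$ variables, a contradiction.

**Step 3. We have $t=0$.** Suppose $t\ge1$, and put $G_j=\sum_i\xi_ig_{ij}$. Then
$$\sum_ja_jG_j(u)=0. \tag{11}$$
If $G_1=0$, then all $g_{i1}=0$ by linear independence of the $\xi_i$, contradicting the minimality of $t$. Let $z^{l_0}$ be the least monomial of $G_1$ in the graded lexicographic order.

Put $\delta=1/(4A^2|\Sigma|)$ and fix a large integer $N$. Consider the point $x$ with coordinates
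$$x_{j,l}=a_ju^l\qquad(1\le j\le t,\ l\in\mathbb N^r,\ |l|<N).$$
For $|l|\le\delta N$, define a linear form $\Lambda_l$ as follows. In $z^l\sum_jy_jG_j(z)$, drop the terms of degree at least $N$ in $z$, and replace each $y_jz^{l'}$ by the variable $x_{j,l'}$. The coefficients of $\Lambda_l$ lie in $\overline{\mathbb F}$. By (11), the convergence of the $G_j$, and the lower bound for $|u_h|$,
$$|\Lambda_l(x)|\ll Q^{A-N/A}\le Q^{A-N/(2A)}\,|u^{l+l_0}| .$$

At every $\sigma\in\Sigma$ use the coordinate forms, except that at the identity embedding we replace $x_{1,l+l_0}$ by $\Lambda_l$ for $|l|\le\delta N$. By the choice of $l_0$, this change is triangular with nonzero diagonal, so the forms remain independent.

There are at most $tN^r$ coordinates, and at least $(\delta N/r)^r$ of them are replaced. Since $\prod_\sigma|\sigma u^l|=1$, the product of all the forms at $x$ is $\ll Q^E$, where
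$$E=A|\Sigma|\,tN^r-\frac N{2A}\Big(\frac{\delta N}r\Big)^r .$$
For $N$ large we have $E<-1$. Also $\|x\|_S\le Q^{AN}$.

Apply Theorem C with parameter $Q^{AN}$. For a non-sparse set of $Q$, the point $x$ lies in one fixed hyperplane. That is,
$$\sum_jp_j(u)\,a_j=0$$
for fixed polynomials $p_j$ over $K$, not all zero. Renumber so that $p_t\ne0$. By Step 2, we have $p_t(u)\ne0$ after removing a sparse set. Then
$$p_t(u)\,b\,\mu_i=\sum_{j<t}a_j\,(p_tg_{ij}-p_jg_{it})(u)$$
is a representation with $t-1$ terms, a contradiction.

Hence $t=0$, and (10) gives $\mu_i=0$ for all $i$. ∎
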